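\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Excision, unique continuation and the generic spectrum of a Riemannian cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
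\maketitle

\begin{abstract}
We prove that, for a finite group acting on a closed connected manifold of dimension at least two, the real eigenspaces of the Laplacian of a generic invariant metric are irreducible. This settles a conjecture of Zelditch, who proved it for free actions when the dimension of the manifold is at least that of every irreducible representation. We obtain the same conclusion for principal bundles with any compact structure group over a base of dimension at least two. For an infinite discrete group acting properly and cocompactly, we show that a generic invariant metric has no square-integrable eigenfunction. The proofs combine a second variation argument with excision and with unique continuation for operator-valued functions.
\end{abstract}

\section{Introduction}

This paper studies the multiplicities of Laplace eigenvalues on manifolds with symmetry. Without symmetry, the eigenvalues on a closed manifold are generically simple, by the work of Albert \cite{Al}, Uhlenbeck \cite{Uh}, and Bando and Urakawa \cite{BU}. If a compact group acts by isometries, each real eigenspace is an orthogonal representation, and the most one can expect is that it be irreducible. In the language of quantum mechanics, there should be no accidental degeneracy. Zelditch \cite{Ze} formulated this as a conjecture for a finite group acting freely on a closed manifold $X$. He proved it when $\dim X$ is at least the dimension of every irreducible representation of the group, and he raised the same question for principal bundles. Affirmative answers have since been given by Jung and Zelditch \cite{JZ} for circle bundles over surfaces, by Cianci, Judge, Lin and Sutton \cite{CJLS} for torus actions, and by Marrocos and Gomes \cite{MG} for a special class of $G$-manifolds. Transitive actions were studied by Schueth \cite{Sc} and by Petrecca and R\"oser \cite{PR}. To our knowledge, the conjecture has remained open for general finite groups, even on surfaces.

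There is a parallel question for infinite covers. The Laplacian on such a cover can have square-integrable eigenfunctions \cite{KOS}. The Landau levels on the $\mathbb Z^2$-cover of a Heisenberg nilmanifold are an example. One expects these eigenvalues to disappear for a generic metric on the base. Discrete results of this kind are known for universal covering trees \cite{BGM} and for $\mathbb Z^d$-periodic graphs \cite{FK}. For a general deck group there is no Floquet decomposition, and the eigenvalues may be embedded in continuous spectrum.

We answer both questions by one argument. Manifolds, metrics and potentials are smooth, and potentials are real. A property is \emph{generic} if it holds on a residual, hence dense, set in the $C^\infty$ topology. Our main results are the following.

\begin{thma}
Let a finite group $G$ act effectively on a closed connected manifold $X$ with $\dim X\geq 2$. For a generic $G$-invariant metric, every real eigenspace of the Laplacian is an irreducible representation of $G$.
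\end{thma}

There is no condition on the representations of $G$, and the action need not be free.

\begin{thmb}
Let an infinite discrete group $G$ act effectively, properly and cocompactly on a connected manifold $X$ with $\dim X\geq 2$. For a generic $G$-invariant metric, the Laplacian has no eigenfunction in $L^2(X)$.
\end{thmb}

Both theorems also hold within each conformal class of invariant metrics. They hold as well for $\Delta_g+V$, where $g$ is fixed and the invariant potential $V$ varies only on a prescribed nonempty invariant open set, however small.

\begin{thmc}
Let a compact Lie group $G$ act on a closed connected manifold $X$ with $\dim X-\dim G\geq 2$. Assume that the set of points with trivial stabilizer is nonempty and connected. For a generic $G$-invariant metric, every real eigenspace of the Laplacian is an irreducible representation of $G$.
\end{thmc}

The assumption on stabilizers holds for every free action, and for every action of a connected group with at least one free orbit. Neither hypothesis of Theorem C can simply be omitted (Remark \ref{rem:sharp}).

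The first variation of an eigenvalue that cannot be split gives finitely many pointwise identities between its eigenfunctions. When the representation is large, these identities do not by themselves lead to a contradiction. We use the second variation, which involves the reduced resolvent and is nonlocal. To analyze it we use two ideas that have analogues in the proof by Xie and Yu of their relative higher index theorem \cite{XY}.

The first idea is to compare an operator on a cover with a model operator that agrees with it on one piece, so that the rest of the manifold drops out. Our model is the Dirichlet problem on a trivially covered ball. Its Green function is a scalar, and the difference between the two resolvents is smoothing. This yields an identity of infinite order at one point. The second idea, which underlies the invertible double construction in \cite{XY}, is to carry out unique continuation with coefficients in an operator algebra attached to the deck group. Here it carries our identity from one point to the whole orbit, where the identity expresses irreducibility. For this we need the strong form of unique continuation \cite{Ar}. Extracting local information from a nonlocal variation also has a precedent in Henry's method of rapidly oscillating solutions \cite{He}, used by Pereira \cite{Pe} for symmetric Euclidean domains.

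The paper is arranged as follows. Section \ref{sec:pre} contains preliminaries. In Section \ref{sec:stable} we introduce stable eigenvalues and compute two variations. In Section \ref{sec:irr} we prove Theorems A and B, using an excision theorem established in Section \ref{sec:exc}. In Section \ref{sec:cpt} we prove Theorem C by cutting and pasting, and give applications. Three standard lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:pre}

This section fixes the setting and collects the operator theory that we need. Throughout, $X$ is a connected manifold without boundary, of dimension $n\geq2$, with an effective action of $G$. We are always in one of two cases:
\begin{enumerate}
\item[(D)] $G$ is discrete, and the action is proper and cocompact;
\item[(C)] $G$ is a compact Lie group, and $X$ is closed.
\end{enumerate}
Given an invariant metric $g$ and an invariant potential $V$, put $L=\Delta_g+V$, with the sign convention $\Delta_g\geq0$. By cocompactness, elliptic estimates hold uniformly on $X$, and $L$ is self-adjoint on $L^2(X)$ with domain $H^2(X)$. We use complex scalars, and write $E_\R$ for the space of real functions in an eigenspace $E$.

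\subsection{Dimension of invariant subspaces}

In case (D), the points with trivial stabilizer form a dense open set of full measure. Thus $L^2(X)$ is a multiple of the regular representation, and we write $\dim K$ for the von Neumann dimension of a closed invariant subspace $K$. In case (C), $\dim K$ is the ordinary dimension. In both cases the following facts hold; see \cite{At} and \cite[Theorem 1.12]{Lu}.
\begin{enumerate}[(1)]
\item The dimension vanishes only on the zero subspace and is additive on orthogonal sums. It is continuous along decreasing sequences of subspaces of finite dimension.
\item If $A$ is bounded and equivariant, then $\dim K=\dim(K\cap\ker A)+\dim\overline{AK}$.
\item The spectral subspace of $L$ for a bounded interval has finite dimension.
\end{enumerate}
By (2), the dimension does not depend on the invariant metric used to define $L^2(X)$.

\subsection{Almost scalar operators}

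Let $E$ be a closed invariant subspace of dimension $d\in(0,\infty)$. For a bounded self-adjoint equivariant operator $A$ on $E$, set
\[
\delta(A)=d-\sup_{c\in\R}\dim\ker(A-c).
\]
This measures how far $A$ is from a scalar in the sense of rank. It will replace analytic perturbation theory, which does not apply to embedded eigenvalues.

\begin{lemma}\label{lem:delta}
\begin{enumerate}[(a)]
\item $\delta(A)=0$ if and only if $A$ is a scalar.
\item $\delta(sA+c)=\delta(A)$ for real $s\neq0$ and $c$, and $\delta(A+A')\leq\delta(A)+\delta(A')$.
\item Let $E_j\subset E$ be closed invariant subspaces and $c_j\in\R$. If the norm of $(A-c_j)|_{E_j}$ tends to $0$, then $\delta(A)\leq d-\limsup\dim E_j$.
\item If $A_j\to A$ in norm, then $\delta(A)\leq\liminf\delta(A_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most one eigenspace of $A$ has dimension greater than $d/2$. So if $\delta(A)=0$, one eigenspace has dimension $d$ and equals $E$. This gives (a). Part (b) follows from $\dim(K\cap K')\geq\dim K+\dim K'-d$ for $K,K'\subset E$.

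For (c), we may assume that $\dim E_j$ has a positive limit. Then the $c_j$ are bounded, and we may assume $c_j\to c$. For $s>0$ and large $j$, the spectral projection $1_{[c-s,c+s]}(A)$ is injective on $E_j$. Its range therefore has dimension at least $\lim\dim E_j$. Let $s\to0$. For (d), apply (c) to $E_j=\ker(A_j-c_j)$, with $c_j$ chosen so that $\dim E_j\geq d-\delta(A_j)-1/j$.
\end{proof}

\subsection{Coefficients in the regular representation}

Let $E$ be an eigenspace of $L$. For $x\in X$ define
\[
e_x\colon E\to L^2(G),\qquad (e_xu)(\gamma)=u(\gamma x).
\]
The map $x\mapsto e_x$ is smooth in the operator norm. This is clear in case (C). In case (D), let $O\Subset O'\Subset X$ be open. Interior estimates and properness give, for every $k$,
\[
\sum_{\gamma}\|u\circ\gamma\|^2_{C^k(O)}\leq C\sum_\gamma\|u\|^2_{L^2(\gamma O')}\leq C'\|u\|^2,
\]
which implies the claim.

Each $e_x$ intertwines the action on $E$ with left translations. Moreover $e_{hx}=\rho_he_x$, where $(\rho_h\xi)(\gamma)=\xi(\gamma h)$. Our main object is the self-adjoint equivariant operator
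\begin{equation}\label{eq:F}
F(x,y)=e_x^*e_y+e_y^*e_x\colon E\to E.
\end{equation}

\section{Stable eigenvalues and their variations}\label{sec:stable}

We now show that generically no eigenvalue can be split, and we derive two consequences of this. Let $\cP$ be one of the following spaces of operators:
\begin{enumerate}
\item[(P1)] the Laplacians of all invariant metrics;
\item[(P2)] the Laplacians of the metrics $e^{2\phi}g_0$, with $g_0$ fixed and $g_0$, $\phi$ invariant;
\item[(P3)] the operators $\Delta_g+V_0+f$, where $g$ and $V_0$ are fixed and invariant, and $f$ is invariant and vanishes outside a fixed nonempty invariant open set $\Omega$.
\end{enumerate}
Each is parametrized by an open subset of a Fr\'echet space, so is a metrizable Baire space. Let $\cF$ be the space of all smooth invariant real functions in cases (P1) and (P2), and of those vanishing outside $\Omega$ in case (P3).

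\subsection{Stability is generic}

\begin{definition}
An eigenvalue $\lambda$ of $L\in\cP$, with eigenspace $E$, is \emph{stable} if for every sequence $L_j\to L$ in $\cP$ there are real numbers $\mu_j\to\lambda$ with
\[
\liminf_{j\to\infty}\dim\ker(L_j-\mu_j)\geq\dim E.
\]
\end{definition}

\begin{proposition}\label{prop:generic}
For a generic $L\in\cP$, every eigenvalue of $L$ is stable.
\end{proposition}

\begin{proof}
For a compact interval $I$ put $m_I(L)=\sup_{\mu\in I}\dim\ker(L-\mu)$. This function is finite, and it is upper semicontinuous by Lemma \ref{lem:usc}. So the sets $\{m_I<r\}$ are open and have nowhere dense boundaries. Remove these boundaries for all rational $r$ and all $I$ with rational endpoints. What remains is a residual set, at whose points all these $m_I$ are continuous.

Let $L$ be such a point, let $\lambda$ be an eigenvalue with eigenspace $E$, and let $L_j\to L$. For each $k$ choose a rational interval $I_k\ni\lambda$ of length less than $1/k$. For large $j$, some $\mu\in I_k$ satisfies $\dim\ker(L_j-\mu)>\dim E-1/k$. A diagonal choice gives the $\mu_j$.
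\end{proof}

\subsection{The first and second variations}\label{sec:var}

Let $\lambda$ be a stable eigenvalue of $L$, with eigenspace $E$ of dimension $d$. In cases (P1) and (P2), assume $\lambda>0$. Put $H=L-\lambda$, and let $P$ be the projection onto $E$. For $\eta>0$ put
\[
P_\eta=1_{[-\eta,\eta]}(H),\qquad R_\eta=H^{-1}(1-P_\eta),\qquad \eps(\eta)=\dim\operatorname{ran}(P_\eta-P).
\]
Then $\|R_\eta\|\leq1/\eta$, $R_\eta P=PR_\eta=0$, and $\eps(\eta)\to0$ as $\eta\to0$. We regard operators of the form $PAP$ as operators on $E$.

We first convert a change of metric into a change of potential.

\begin{lemma}\label{lem:pot}
Let $f\in\cF$ and $t_j=1/j$. There are real numbers $\nu_j\to0$ and functions $r_j\in\cF$ such that $\|r_j\|_\infty\leq Ct_j(t_j+|\nu_j|)$ and
\[
\liminf_{j\to\infty}\dim\ker(H+W_j)\geq d,\qquad\text{where } W_j=t_jf-\nu_j+r_j.
\]
\end{lemma}

\begin{proof}
In case (P3), apply stability to $L+t_jf$ and take $r_j=0$.

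In the other cases put $a=(n-2)/2\geq0$. Since $\lambda>0$, there is a smooth invariant real solution $\phi$ of
\[
-(a\Delta_g+2\lambda)\phi=f.
\]
This is trivial if $a=0$. Otherwise it follows from the Lax--Milgram lemma on the invariant $H^1_{\rm loc}$ functions and elliptic regularity. For every smooth $\psi$ we have
\[
\Delta_{e^{2\psi}g}(e^{-a\psi}w)=e^{-(a+2)\psi}\bigl(\Delta_g-a\Delta_g\psi+a^2|d\psi|^2\bigr)w.
\]
Apply stability to $g_j=e^{2t_j\phi}g$, and write $\mu_j=\lambda+\nu_j$. Multiplication by $e^{at_j\phi}$ maps $\ker(\Delta_{g_j}-\mu_j)$ isomorphically onto $\ker(H+W_j)$, where $W_j$ has the stated form with
\[
r_j=a^2t_j^2|d\phi|^2-\lambda\bigl(e^{2t_j\phi}-1-2t_j\phi\bigr)-\nu_j\bigl(e^{2t_j\phi}-1\bigr).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:var}
\begin{enumerate}[(a)]
\item $PfP$ is a scalar for every $f\in\cF$.
\item For all $f_1,f_2\in\cF$ and $\eta>0$,
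\[
\delta\bigl(Pf_1R_\eta f_2P+Pf_2R_\eta f_1P\bigr)\leq2\eps(\eta).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $f\in\cF$ and take $W_j$ from Lemma \ref{lem:pot}. Put $s_j=\|W_j\|_\infty$, so that $s_j\leq C(t_j+|\nu_j|)\to0$. We may assume $\eps(\eta)<d$, since otherwise (b) is trivial. Constants below may depend on $\eta$ and $f$.

The subspace $K_j=\ker(H+W_j)\cap\ker(P_\eta-P)$ satisfies $\liminf\dim K_j\geq d-\eps(\eta)$. For $w\in K_j$ and $u=Pw$ we have
\[
w-u=(1-P_\eta)w=R_\eta Hw=-R_\eta W_jw.
\]
Hence $\|w-u\|\leq s_j\|w\|/\eta$, and $\|w\|\leq2\|u\|$ for large $j$. Thus $E_j=PK_j$ is a closed invariant subspace of $E$ with $\dim E_j=\dim K_j>0$.

Since $PW_jw=-PHw=0$, we get $PW_ju=PW_jR_\eta W_jw$. Therefore
\begin{equation}\label{eq:schur}
\bigl\|(PW_jP-PW_jR_\eta W_jP)u\bigr\|\leq2\eta^{-2}s_j^3\|u\|\qquad(u\in E_j).
\end{equation}
In particular,
\[
\|(t_jPfP-\nu_j)u\|\leq C(t_j+|\nu_j|)^2\|u\|\qquad(u\in E_j).
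\]
As $E_j\neq0$ and $t_j+|\nu_j|\to0$, this forces $|\nu_j|\leq Ct_j$. Divide by $t_j$ and apply Lemma \ref{lem:delta}(c) to obtain $\delta(PfP)\leq\eps(\eta)$. Letting $\eta\to0$ proves (a).

By (a), $PW_jP$ is a scalar. Since $R_\eta P=PR_\eta=0$ and $\|r_j\|_\infty\leq Ct_j^2$,
\[
PW_jR_\eta W_jP=t_j^2\,PfR_\eta fP+O(t_j^3).
\]
Divide \eqref{eq:schur} by $t_j^2$. Lemma \ref{lem:delta}(c) now gives $\delta(PfR_\eta fP)\leq\eps(\eta)$. Apply this to $f_1+f_2$ and $f_1-f_2$, subtract, and use Lemma \ref{lem:delta}(b). This proves (b).
\end{proof}

\section{An irreducibility theorem}\label{sec:irr}

The goal of this section is the following theorem. Together with Proposition \ref{prop:generic}, it implies Theorems A and B, as well as their versions for (P2) and (P3).

\begin{theorem}\label{thm:irr}
Assume \textup{(D)}. If $L\in\cP$ has a stable eigenvalue with eigenspace $E$, then $G$ is finite and $E_\R$ is an irreducible representation of $G$.
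\end{theorem}

We prepare two lemmas, which will be used again in case (C). The first is unique continuation modulo scalars.

\begin{lemma}\label{lem:uc}
Let $Y$ be a connected Riemannian manifold and $v$ a smooth real function on $Y$. Let $A$ be a norm-smooth function on $Y$, with values in the bounded self-adjoint operators on $E$, such that $(\Delta_Y+v)A=0$. If all Taylor coefficients of $A$ at one point are scalars, then $A(x)$ is a scalar for every $x\in Y$.
\end{lemma}

\begin{proof}
For unit vectors $u,u'\in E$, the real function $\langle u,Au\rangle-\langle u',Au'\rangle$ solves the same equation and vanishes to infinite order at a point. By Aronszajn's theorem \cite{Ar}, such a solution vanishes on all of $Y$. So the quadratic form of $A(x)$ is constant on the unit sphere of $E$.
\end{proof}

\begin{lemma}\label{lem:crit}
Let $E$ be an eigenspace, in case \textup{(D)} or \textup{(C)}. Suppose that $e_y\neq0$ and that $F(hy,y)$ is a scalar for every $h\in G$. Then $E_\R$ is irreducible and embeds isometrically and equivariantly in $L^2(G;\R)$.
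\end{lemma}

\begin{proof}
Taking $h=1$ gives $e_y^*e_y=c>0$. So $J=c^{-1/2}e_y$ is an equivariant isometry that maps real functions to real functions. For a unit vector $u\in E_\R$,
\[
\langle Ju,\rho_hJu\rangle=\tfrac12\langle Ju,(\rho_h+\rho_h^*)Ju\rangle=\tfrac1{2c}\langle u,F(hy,y)u\rangle,
\]
and the last expression does not depend on $u$. Hence all these vectors $Ju$ define the same state on the von Neumann algebra generated by the $\rho_h$.

By the commutation theorem for the regular representation \cite{Di}, this algebra contains every bounded operator that commutes with left translations. Suppose that $E_\R=E_1\oplus E_2$ is an orthogonal sum of nonzero closed invariant subspaces. The algebra then contains the projection onto the complexification of $JE_1$. The state takes the value $1$ on this projection if $u\in E_1$, and the value $0$ if $u\in E_2$. This is a contradiction.
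\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
If $\lambda=0$ in case (P1) or (P2), then $E$ consists of the constant functions. So $X$ has finite volume, $G$ is finite, and the theorem holds. We may therefore assume that we are in the setting of Section \ref{sec:var}.

Choose a small ball $B\subset X$ whose translates are pairwise disjoint, with $B\subset\Omega$ in case (P3). A nonzero eigenfunction does not vanish on an open set, so there is $y\in B$ with $e_y\neq0$. The function $x\mapsto F(x,y)$ is defined on all of $X$, and it satisfies
\[
(\Delta_g+V-\lambda)F(\cdot,y)=0.
\]
By Theorem \ref{thm:exc} below, its Taylor coefficients at $y$ are scalars. By Lemma \ref{lem:uc}, it is scalar at every point of $X$, and in particular on the orbit of $y$. Lemma \ref{lem:crit} shows that $E_\R$ is an irreducible subrepresentation of $\ell^2(G;\R)$. By Lemma \ref{lem:diffuse}, $G$ is finite.
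\end{proof}

\section{Excision for the reduced resolvent}\label{sec:exc}

Here we prove the local statement used above. We formulate it so that it covers case (C) as well.

In case (C), fix an $\operatorname{Ad}(G)$-invariant inner product on the Lie algebra. It gives a bi-invariant metric $g_G$, a Haar measure and a Casimir operator. Let $L^2(X)_\kappa$ be the closed sum of the isotypic components on which the Casimir operator equals $\kappa$. Every bounded equivariant operator preserves this space. Let $\cH\subset L^2(G)$ be the $\kappa$-eigenspace of the Laplacian of $g_G$. In case (D) we put $\kappa=0$, $L^2(X)_\kappa=L^2(X)$ and $\cH=\ell^2(G)$.

\begin{definition}
A \emph{product chart} is an equivariant open embedding $B\times G\to X$ that pulls $g$ back to a product metric $g_B+g_G$. Here $B$ is a ball of dimension $b\geq2$. We identify $B$ with $B\times\{1\}$.
\end{definition}

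In case (D), every ball with pairwise disjoint translates gives a product chart. In a product chart, the elements of $L^2(X)_\kappa$ restrict to elements of $L^2(B;\cH)$, and $H$ acts on them as the scalar operator
\[
H_B=\Delta_B+V+\kappa-\lambda.
\]
An eigenfunction $u\in L^2(X)_\kappa$ restricts to the function $x\mapsto e_xu$.

\begin{theorem}\label{thm:exc}
Let $\lambda$ be a stable eigenvalue as in Section \ref{sec:var}, and suppose that $E\subset L^2(X)_\kappa$. Let $B\times G$ be a product chart, contained in $\Omega$ in case \textup{(P3)}. Then for each $y\in B$, all Taylor coefficients at $y$ of the function $x\mapsto F(x,y)$ on $B$ are scalars.
\end{theorem}

\subsection{Comparison with the Dirichlet problem}

Replace $B$ by a small geodesic ball about $y$ on which $H_B$ is positive with Dirichlet conditions. Let $\cG$ be its inverse, acting on $L^2(B;\cH)$. The kernel $\cG(x,x')$ is a real symmetric \emph{scalar} function, smooth off the diagonal. We use its classical leading asymptotics \cite{Mi}:
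\begin{equation}\label{eq:green}
\cG(x,y)=(1+o(1))\,\Phi(\operatorname{dist}(x,y))\quad\text{as }x\to y.
\end{equation}
Here $\Phi(r)=c_br^{2-b}$ with $c_b>0$ if $b\geq3$, and $\Phi(r)=-\frac1{2\pi}\log r$ if $b=2$.

Fix $\eta>0$ and smaller concentric balls $B'\Subset B''\Subset B$. Define a bounded self-adjoint operator $S$ on $L^2(B;\cH)$ by
\[
Sh=(R_\eta h)|_B-\cG h,
\]
where $h$ is extended by zero. The next lemma says that the part of $X$ outside the chart contributes only a smoothing term.

\begin{lemma}\label{lem:smooth}
For every $m\geq0$ there is a constant $C$ such that
\[
\|Sh\|_{C^m(B';\cH)}\leq C\|h\|_{L^1(B;\cH)}
\]
for all $h\in L^2(B;\cH)$ supported in $B'$.
\end{lemma}

\begin{proof}
Interior Sobolev estimates for $H_B$ hold for $\cH$-valued functions: sum the squares of the scalar estimates over an orthonormal basis of $\cH$. For $w\in L^2(X)_\kappa$ we have $\|H^kP_\eta w\|\leq\eta^k\|P_\eta w\|$ for all $k$. Hence, for all $l$,
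\begin{equation}\label{eq:Peta}
\|P_\eta w\|_{C^l(B'';\cH)}\leq C_l\|P_\eta w\|_{L^2(X)}.
\end{equation}
For any $h\in L^2(B;\cH)$ we have $H_BSh=-(P_\eta h)|_B$. Interior estimates and \eqref{eq:Peta} give
\begin{equation}\label{eq:int}
\|Sh\|_{C^m(B';\cH)}\leq C\bigl(\|Sh\|_{L^2(B;\cH)}+\|P_\eta h\|_{L^2(X)}\bigr).
\end{equation}
In particular, $S$ and $P_\eta$ are both bounded from $L^2$ to $C^0(B';\cH)$. Both are self-adjoint, so duality gives
\[
\|Sh\|_{L^2(B;\cH)}+\|P_\eta h\|_{L^2(X)}\leq C\|h\|_{L^1(B;\cH)}
\]
for $h$ supported in $B'$. Substitute this in \eqref{eq:int}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exc}}

Fix a unit vector $u_0\in E$ and put
\[
F^\circ(x,x')=F(x,x')-\langle u_0,F(x,x')u_0\rangle.
\]
We must show that $F^\circ(\cdot,y)$ vanishes to infinite order at $y$. Suppose it does not. In normal coordinates $z\in\R^b$ centered at $y$,
\[
F^\circ(z,y)=p(z)+O(|z|^{m+1}),
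\]
where $p\neq0$ is an operator-valued homogeneous polynomial of some degree $m\geq0$. Since $H_BF^\circ(\cdot,y)=0$, the polynomial $p$ is harmonic for the Euclidean Laplacian. So there is a real harmonic homogeneous polynomial $q$ of degree $m$ such that
\[
A=\int_{S^{b-1}}q(\zeta)p(\zeta)\,d\zeta\neq0.
\]
The operator $A$ is self-adjoint and equivariant, and $\langle u_0,Au_0\rangle=0$. Thus $A$ is not a scalar. We will show that $\delta(A)=0$, contradicting Lemma \ref{lem:delta}(a).

\medskip\noindent\textbf{Step One: the test potentials.}
Choose a nonzero smooth function $\chi\geq0$ with compact support in $(1,2)$. For small $s>0$ put
\[
f_s(z)=\chi(|z|/s)\,q(z/s).
\]
By orthogonality of spherical harmonics, $f_s$ has zero Lebesgue integral against every polynomial of degree less than $m$. Taylor's formula therefore gives
\begin{equation}\label{eq:mom}
\Bigl|\int_Bf_s\,w\,d\mathrm{vol}\Bigr|\leq Cs^{b+m}\|w\|_{C^m(B')}
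\end{equation}
for every scalar function $w$. Let $k_s\geq0$ be a smooth function of integral $1$, supported in a ball about $y$ of radius less than $s/2$. This radius will be chosen in Step Three.

Extend $f_s$ and $k_s$ to invariant functions on $X$. They belong to $\cF$. By Proposition \ref{prop:var}(b),
\begin{equation}\label{eq:Ts}
T_s=Pf_sR_\eta k_sP+Pk_sR_\eta f_sP\quad\text{satisfies}\quad\delta(T_s)\leq2\eps(\eta).
\end{equation}
Writing $R_\eta=\cG+S$ in the chart splits $T_s$ as $T_s'+T_s''$. Because the kernel of $\cG$ is scalar and symmetric,
\[
T_s'=\iint_{B\times B}f_s(x)\,k_s(x')\,\cG(x,x')\,F(x,x')\,dx\,dx',
\]
where $dx$ is the Riemannian measure.

\medskip\noindent\textbf{Step Two: the smoothing part.}
Let $u,u'\in E$. We have $\|k_su'\|_{L^1(B;\cH)}\leq C\|u'\|$, uniformly in $s$. By Lemma \ref{lem:smooth}, the scalar function
\[
x\mapsto\bigl\langle e_xu,(Sk_su')(x)\bigr\rangle_{\cH}
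\]
has $C^m(B')$-norm at most $C\|u\|\|u'\|$. Then \eqref{eq:mom} bounds the norm of $Pf_sSk_sP$, and hence of its adjoint. We conclude that
\begin{equation}\label{eq:rem}
\|T_s''\|\leq Cs^{b+m},
\end{equation}
where $C$ may depend on $\eta$ but not on $s$ or $k_s$.

\medskip\noindent\textbf{Step Three: the singular part.}
Up to a real scalar, $T_s'$ is unchanged if we replace $F$ by $F^\circ$. The product $\cG F^\circ$ is norm-continuous off the diagonal. So we can choose the support of $k_s$ so small that the resulting integral differs in norm by at most $s^{b+m}$ from
\[
I_s=\int_Bf_s(x)\,\cG(x,y)\,F^\circ(x,y)\,dx.
\]
Put $\sigma_s=s^{b+m}\Phi(s)$. For every $b\geq2$, we have $\Phi(sr)/\Phi(s)\to r^{2-b}$ uniformly for $r\in[1,2]$. Substituting $z=s\zeta$ and using \eqref{eq:green}, we obtain the norm limit
\[
\lim_{s\to0}\frac{I_s}{\sigma_s}=\int_{\R^b}\chi(|\zeta|)\,|\zeta|^{2-b}q(\zeta)p(\zeta)\,d\zeta=cA,
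\qquad c=\int_1^2\chi(r)r^{2m+1}dr>0.
\]
Since $\Phi(s)\to\infty$, the error just introduced and the term \eqref{eq:rem} are both $o(\sigma_s)$. Hence there are real numbers $c_s$ with
\[
\sigma_s^{-1}T_s-c_s\longrightarrow cA\quad\text{in norm.}
\]
By \eqref{eq:Ts} and Lemma \ref{lem:delta}(b),(d), we get $\delta(A)\leq2\eps(\eta)$. The operator $A$ does not depend on $\eta$. Letting $\eta\to0$ gives $\delta(A)=0$, as required. \qed

\section{Compact groups and applications}\label{sec:cpt}

We turn to Theorem C. We assume its hypotheses and take $\cP$ to be (P1). For $\dim G>0$, a general invariant metric has no product chart. We therefore paste in a piece that has such charts, without changing the eigenspace as a representation.

\subsection{Cutting and pasting along a graph}

Let $X_0$ be the open set of points with trivial stabilizer. Then $\pi\colon X_0\to M_0=X_0/G$ is a principal bundle, and $b=\dim M_0\geq2$.

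\begin{definition}
An invariant metric has a \emph{flat piece} over a connected open set $U\subset M_0$ if on $\pi^{-1}(U)$ it equals $\pi^*g_U+g_G$. Here the horizontal distribution is required to be a flat connection whose holonomy group is dense in $G$.
\end{definition}

\begin{proposition}\label{prop:paste}
Let $\lambda>0$ be a stable eigenvalue of $\Delta_g$, with eigenspace $E$. There are an invariant metric $g'$ with a flat piece and a stable eigenvalue $\lambda'>0$ of $\Delta_{g'}$ whose real eigenspace is isomorphic to $E_\R$ as a representation of $G$.
\end{proposition}

\begin{proof}
\emph{The model piece.} Since $X_0$ is connected, the homomorphism $\pi_1(M_0)\to\pi_0(G)$ is onto. Choose a finite connected piecewise smooth graph $K_0\subset M_0$ such that $\pi_1(K_0)\to\pi_0(G)$ is onto. The identity component $G^0$ has a dense subgroup generated by finitely many elements $h_1,\dots,h_l$. Attach to $K_0$, one at a time and each at a single point, $l$ small circles that are contractible in $M_0$. This is possible because $b\geq2$. Call the resulting graph $K$.

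The group $\pi_1(K)$ is free. So $\pi_1(K)\to\pi_0(G)$ lifts to a homomorphism $\theta\colon\pi_1(K)\to G$ that sends the new generators to $h_1,\dots,h_l$. The image of $\theta$ is dense. Let $U$ be an open neighborhood of $K$ that deformation retracts onto $K$. A principal $G$-bundle over a graph is determined by its homomorphism from $\pi_1$ to $\pi_0(G)$. Hence $X_0|_U$ carries a flat connection with holonomy $\theta$. Let $g_1=\pi^*g_U+g_G$ be the associated metric on $\pi^{-1}(U)$, for any metric $g_U$.

Choose cutoffs $\chi_i\colon M_0\to[0,1]$ that equal $1$ near $K$ and whose compact supports lie in $U$ and decrease to $K$. Put
\[
g_{i,t}=(1-t\chi_i)g+t\chi_ig_1,\qquad 0\leq t\leq1.
\]
Each $g_{i,1}$ has a flat piece over a connected neighborhood of $K$. The metrics $g_{i,t}$ are uniformly bi-Lipschitz to $g$. They equal $g$ outside sets whose volumes tend to $0$. By Lemma \ref{lem:thin}, each eigenvalue of $g_{i,t}$ converges to the corresponding eigenvalue of $g$, uniformly in $t$.

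\emph{Persistence of stability.} We use analytic continuation of eigenvalues, a familiar device in questions of generic simplicity; see for instance \cite{HJ}. List the eigenvalues with multiplicity, so that at $g$
\[
\lambda_k<\lambda=\lambda_{k+1}=\dots=\lambda_{k+d}<\lambda_{k+d+1}.
\]
Let $\mathcal O$ be the open set of invariant metrics with $\lambda_k<\lambda_{k+1}$ and $\lambda_{k+d}<\lambda_{k+d+1}$. For large $i$, the whole segment $t\mapsto g_{i,t}$ lies in $\mathcal O$. Fix such an $i$ and put $g'=g_{i,1}$.

On $\mathcal O$ let $\Pi$ be the spectral projection for $\lambda_{k+1},\dots,\lambda_{k+d}$, and put
\[
\Theta=d\,\tr(\Delta^2\Pi)-(\tr\Delta\Pi)^2=\sum_{k<\alpha<\beta\leq k+d}(\lambda_\alpha-\lambda_\beta)^2.
\]
Along any line segment in $\mathcal O$, the Laplacians form an analytic family with common domain $H^2(X)$. So $\Pi$ and $\Theta$ are real analytic along the segment \cite[Chapter VII]{Ka}.

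Stability says precisely that $\Theta$ vanishes near $g$. Let $Z$ be the interior of the zero set of $\Theta$. If a convex open subset of $\mathcal O$ meets $Z$, then it lies in $Z$, by analyticity along segments. So $Z$ is both open and closed in $\mathcal O$, and therefore $g'\in Z$. This means that $\lambda'=\lambda_{k+1}(g')>0$ is a stable eigenvalue of multiplicity $d$. Finally, $\Pi$ is a continuous family of real equivariant projections along the segment from $g$ to $g'$. Their ranges are therefore isomorphic as real representations.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition \ref{prop:generic}, it suffices to show that a stable eigenvalue $\lambda$ has irreducible real eigenspace. This is clear for $\lambda=0$. For $\lambda>0$, Proposition \ref{prop:paste} allows us to assume that $g$ has a flat piece over some $U$. A horizontal section over a small ball in $U$ gives a product chart $B\times G$.

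We first show that the Casimir operator is a scalar on $E$. Let $h$ be an invariant symmetric $2$-tensor. By stability, $\Delta_{g+th}$ has an eigenvalue $\lambda(t)$ of multiplicity $d$ near $\lambda$ for small $t$. This eigenvalue and its spectral projection are analytic in $t$. Differentiating the Rayleigh quotient gives
\[
\dot\lambda(0)\|u\|^2=\int_X\Bigl(-h(\nabla u,\nabla u)+\tfrac12(\tr h)\bigl(|\nabla u|^2-\lambda u^2\bigr)\Bigr)\qquad(u\in E_\R).
\]
Take $h=\phi\,g_G$, where $\phi\geq0$ is a nonzero function with compact support in $B$. We have $|\nabla u|^2-\lambda u^2=-\frac12\Delta(u^2)$. So for a unit vector $u\in E_\R\cap L^2(X)_\kappa$,
\[
\dot\lambda(0)=-\kappa\int_X\phi\,u^2-\frac{\dim G}{4}\int_X(\Delta\phi)\,u^2.
\]
By Proposition \ref{prop:var}(a), neither integral depends on $u$. The first is positive by unique continuation. Hence only one value of $\kappa$ occurs in $E$.

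Choose $y\in B$ with $e_y\neq0$. By Theorem \ref{thm:exc}, the Taylor coefficients of $F(\cdot,y)|_B$ at $y$ are scalars. Let $Y$ be the leaf through $y$ of the flat connection. It is a connected Riemannian covering of $U$. Computing in product charts along $Y$ gives
\[
(\Delta_Y+\kappa-\lambda)F(\cdot,y)=0\quad\text{on }Y.
\]
By Lemma \ref{lem:uc}, $F(x,y)$ is a scalar for all $x\in Y$. The leaf contains $\gamma y$ for all $\gamma$ in a dense subgroup of $G$. By continuity, $F(\gamma y,y)$ is a scalar for every $\gamma\in G$. Lemma \ref{lem:crit} completes the proof.
\end{proof}

\subsection{Applications}

\begin{corollary}
Let $M$ be a closed connected manifold of dimension at least two. A generic metric on $M$, or a generic metric in any given conformal class, has both of the following properties.
\begin{enumerate}[(a)]
\item On every connected Galois cover of finite degree $N$, all real eigenspaces are irreducible under the deck group. In particular, all multiplicities are at most $2\sqrt N$.
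\item If $\pi_1(M)$ is infinite, the Laplacian on the universal cover has no eigenvalue. Equivalently, its spectral density function $\lambda\mapsto\dim\operatorname{ran}1_{(-\infty,\lambda]}(\Delta)$ is continuous.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\pi_1(M)$ is finitely generated, so $M$ has countably many finite Galois covers. Intersect the residual sets given by Proposition \ref{prop:generic} for these covers and for the universal cover, and apply Theorem \ref{thm:irr}. An irreducible real representation of a group of order $N$ has dimension at most $2\sqrt N$.
\end{proof}

\begin{remark}\label{rem:sharp}
Some hypothesis on the dimension is needed in Theorems A and C. For the trivial group acting on the circle, every metric has double eigenvalues.

Some hypothesis on stabilizers is needed in Theorem C, for a reason already visible in \cite{PR}. Let $SU(3)\times SU(3)$ act on the first factor of $SU(3)\times Z$, where $Z$ is any closed connected manifold. The isotropy representation on the first factor is irreducible and nontrivial, so every invariant metric is a warped product. The representations of $SU(3)$ with highest weights $(0,8)$ and $(4,5)$ have the same Casimir eigenvalue, and their dimensions are $45$ and $165$. Separation of variables shows that every invariant metric has reducible eigenspaces.
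\end{remark}

Our arguments leave the following points undecided.

\begin{question}
Does Theorem C hold for a free action of a compact connected nonabelian group whose quotient is a circle? In Theorem B, can one residual set of metrics on a closed manifold serve for all of its infinite Galois covers at once?
\end{question}

\appendix

\section{Technical lemmas}

For completeness we prove the three standard facts used above.

\begin{lemma}\label{lem:usc}
If $L_j\to L$ in $\cP$ and $\mu_j\to\mu$, then
\[
\limsup\dim\ker(L_j-\mu_j)\leq\dim\ker(L-\mu).
\]
Consequently $m_I$ is upper semicontinuous for each compact interval $I$.
\end{lemma}

\begin{proof}
The coefficients converge uniformly on $X$. So for $w\in\ker(L_j-\mu_j)$,
\[
\|(L-\mu)w\|\leq o(1)\|w\|_{H^2}\leq o(1)\bigl(\|(L-\mu)w\|+\|w\|\bigr),
\]
and hence $\|(L-\mu)w\|\leq o(1)\|w\|$, uniformly in $w$. For $\eta>0$ and large $j$, the projection $1_{[-\eta,\eta]}(L-\mu)$ is therefore injective on $\ker(L_j-\mu_j)$. Compare dimensions and let $\eta\to0$. The last assertion follows from the compactness of $I$.
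\end{proof}

\begin{lemma}\label{lem:thin}
Let $X$ be closed. Let $g_i$ be metrics with $C^{-1}g\leq g_i\leq Cg$, such that $g_i=g$ outside sets $N_i$ with $\operatorname{vol}_g(N_i)\to0$. Then $\lambda_k(g_i)\to\lambda_k(g)$ for every $k$.
\end{lemma}

\begin{proof}
Using the first $k$ eigenfunctions of $g$ in the min-max principle gives $\limsup\lambda_k(g_i)\leq\lambda_k(g)$.

For the converse, pass to a subsequence along which $\lambda_k(g_i)$ tends to its lower limit $\ell$. The first $k$ orthonormal eigenfunctions of $g_i$ are bounded in $H^1$. We may assume that they converge weakly in $H^1$ and strongly in $L^2$. The volume densities are bounded and converge in measure, so the limits are orthonormal for $g$.

Let $u$ be a unit linear combination of the limits, and let $u_i$ be the same combination of the eigenfunctions of $g_i$. Then $1_{X\setminus N_i}du_i$ converges weakly to $du$ in $L^2$. Therefore
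\[
\int_X|du|_g^2\leq\liminf\int_{X\setminus N_i}|du_i|_g^2\leq\ell.
\]
The min-max principle gives $\lambda_k(g)\leq\ell$.
\end{proof}

\begin{lemma}\label{lem:diffuse}
If $G$ is discrete and $\ell^2(G;\R)$ has an irreducible subrepresentation, then $G$ is finite.
\end{lemma}

\begin{proof}
Let $K$ be the complexification of such a subrepresentation. A bounded self-adjoint equivariant operator on $K$ has the form $A_1+iA_2$, with $A_1$ real symmetric and $A_2$ real skew-symmetric, both equivariant. By irreducibility and the spectral theorem, $A_1$ and $A_2^2$ are scalars. So the operator has at most two spectral values. Thus $K$ is not an orthogonal sum of three nonzero invariant subspaces, and it contains an irreducible complex subrepresentation $K'$.

Restriction maps the von Neumann algebra generated by left translations onto $\mathcal B(K')$. So $\mathcal B(K')$ is isomorphic to a direct summand of an algebra with a faithful finite trace, and $K'$ is finite dimensional. For an orthonormal basis $(\xi_\alpha)$ of $K'$, the sum $\sum_{\alpha,\beta}|\langle\gamma\xi_\alpha,\xi_\beta\rangle|^2$ is a positive constant independent of $\gamma\in G$. If $G$ were infinite, each term would tend to $0$ as $\gamma\to\infty$.
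\end{proof}

\end{document}
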